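# The Mordell–Weil theorem for abelian towers of function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian scheme with no isotrivial factor over a smooth variety $U$ in characteristic zero. We prove that the sections of $A$ over the maximal abelian étale cover of $U$ form a finitely generated group. In particular, every non-isotrivial elliptic curve over $\mathbf C(t)$ has bounded rank over the fields $\mathbf C(t^{1/n})$. The theorem also answers Silverman's question whether the rank can go to infinity in an unramified abelian tower: it cannot.

## 1. Introduction

For a surface fibered over a curve, the Shioda–Tate formula reduces the Picard number to the Mordell–Weil rank of the Jacobian fibration. Assuming Tate's conjecture, Rosen and Silverman [RS] expressed this rank by a sum over primes for elliptic surfaces, and Wong [Wo] did so in higher genus. Silverman used the formula to study the rank under abelian base change, and asked whether it can go to infinity in an unramified abelian tower [Si2, §1]. We settle this unconditionally, in all dimensions.

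Let $U$ be a smooth connected variety over an algebraically closed field of characteristic zero. An abelian scheme $A\to U$ has *no isotrivial factor* if no nonzero abelian subvariety of its geometric generic fiber is isogenous to one defined over the ground field. For an elliptic curve this means that $j$ is nonconstant. Put $A(U^{ab})=\bigcup A(U')$, where $U'$ runs over the connected finite abelian étale covers of $U$.

**Theorem 1.** *If $A$ has no isotrivial factor, then $A(U^{ab})$ is finitely generated.*

**Corollary 2.** *In characteristic zero the following hold.*

(a) *Let $E/\mathbf C(t)$ be a non-isotrivial elliptic curve. All its points over $\bigcup_n\mathbf C(t^{1/n})$ are defined over a single field $\mathbf C(t^{1/n_0})$.*

(b) *The rank of a non-isotrivial elliptic surface over a curve $C$ is bounded over all abelian covers $C'\to C$ unramified outside a fixed finite set.*

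(c) *Let $X\to C$ be a fibered complex projective surface whose Jacobian has no isotrivial factor. There is one divisor on $X$ with the following property. For every cover as in (b), the components of its preimage and the fiber components span $NS(X')\otimes\mathbf Q$, where $X'$ is a resolution of $X\times_CC'$.*

(d) *Let $A$ be as in Theorem 1, and let $\widetilde U$ be the limit of all connected finite étale covers of $U$. For each $d$, only finitely many irreducible representations of $\pi_1(U)$ of dimension at most $d$ occur in $A(\widetilde U)\otimes\mathbf C$.*

### Previous results

Over a number field, and assuming Tate's conjecture, Silverman [Si1, Si2] bounded the rank by a constant times the number of Galois orbits on the covering group. Ellenberg [El] removed Tate's conjecture, Pacheco [Pac] treated abelian varieties, and Pál [Pál] improved the constant. These bounds are unbounded along a tower. Over $\mathbf C$ they are linear in the degree of the cover.

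Boundedness was known for special families, by work of Shioda [Sh], Stiller [St], Fastenberg [Fa], Berger [Be] and Ulmer–Zarhin [UZ]. Ellenberg [El] raised the question for $\ell$-adic Lie towers, and proved finite rank over $\mathbf C(t^{1/\ell^\infty})$ under hypotheses on the image of a Galois representation. To my knowledge, (a) was open in general even when $n$ runs over the powers of one prime.

Theorem 1 is a geometric analogue of the Kato–Rohrlich theorem on elliptic curves over cyclotomic towers. It is false in characteristic $p$, by Ulmer [Ul]. We do not treat isotrivial abelian varieties, and our bound is not uniform in $A$.

### Method

Suppose that a character of large order $n$ occurs in the Mordell–Weil group. We reduce modulo a prime $p\nmid n$ between $\log n$ and $(\log n)^2$. Because sections lift to characteristic zero, their classes stay in the Hodge filtration under all iterates of the Deligne–Illusie divided Frobenius. This produces $\gg\varphi(n)$ characters that we call *active* (§4).

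We then show that few characters are active. A character is determined by a line bundle and its local exponents. Only $p^{O(1)}$ line bundles can occur, because Frobenius multiplies degrees on the Picard variety by $p$, while multiplication by $p$ multiplies them by $p^2$ (§5). The exponents must therefore vary, and this forces Manin's map to take nonzero values in a line bundle of negative degree (§6).

The iteration is a linear analogue of the Higgs–de Rham flow of Lan, Sheng and Zuo [LSZ]. Playing Frobenius against ampleness goes back to Raynaud's proof of Kodaira vanishing in [DI].

## 2. Reductions

When the Chow trace is zero, the Mordell–Weil group is finitely generated (Lang–Néron) and is unchanged by extending the algebraically closed ground field [Co]. We may therefore work over $\mathbf C$.

We use the following facts about an abelian scheme $B\to U$ [De, §§4.1, 4.2, 4.4].

* The local system $H_1(B,\mathbf Q)$ is semisimple, and its algebraic monodromy group has semisimple identity component.
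* $B$ has no isotrivial factor exactly when no nonzero sub-local system has finite monodromy.
* The endomorphism algebra of the local system carries a Hodge structure, whose rational classes of type $(0,0)$ form $\operatorname{End}(B)\otimes\mathbf Q$.

The exponential sequence gives a functorial map
$$\kappa:B(U)\otimes\mathbf Q\to H^1(U,H_1(B,\mathbf Q)).$$
It is injective if $B$ has no isotrivial factor. Indeed, a section with zero integral class is divisible by every integer, by Riemann's existence theorem, so it vanishes by Lang–Néron.

**Reduction to curves.** We may take $U$ quasi-projective. By Lefschetz there is a smooth curve $U_0\subset U$ with $\pi_1(U_0)\to\pi_1(U)$ surjective. For each finite étale cover, restriction to the preimage of $U_0$ is injective on $H^1$ and on torsion sections. Thus $A(U^{ab})$ injects into $A(U_0^{ab})$. The monodromy is unchanged, so we may assume that $U$ is a curve.

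**Reduction to finite rank.** Put $\Gamma=\pi_1(U)$ and $H=H_1(A_x,\mathbf Z)$. The Zariski closure of the image of $[\Gamma,\Gamma]$ contains the connected monodromy group, so it fixes no nonzero vector of $H_{\mathbf Q}$. Hence finitely many elements of $[\Gamma,\Gamma]$ have no common fixed vector. It follows that
$$A(U^{ab})_{\rm tors}=(H_{\mathbf Q}/H)^{[\Gamma,\Gamma]}$$
is finite, say of order $m$.

Suppose that $A(U^{ab})\otimes\mathbf Q=A(U')\otimes\mathbf Q$ for some finite abelian cover $U'$. For $P\in A(U^{ab})$ and $\gamma\in\pi_1(U')$, the point $\gamma P-P$ is torsion. So $mP\in A(U')$, and $A(U^{ab})$ is finitely generated.

Since $\Gamma$ has finitely many characters of each order, it suffices to prove:

$$\text{The characters of }\Gamma\text{ occurring in }A(U^{ab})\otimes\mathbf C\text{ have bounded order.}\tag{1}$$

**Standing assumptions.** Theorem 1 for $U$ follows from Theorem 1 for any curve dominating $U$. Every abelian variety over $\mathbf C(U)$ is an isogeny factor of a Jacobian. By semistable reduction we may thus assume the following.

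* $U=C\setminus S$, where $C$ is smooth projective of genus $g\ge2$ and $S$ is finite and nonempty.
* $A$ is an isogeny factor of the Jacobian $J$ of a fibration $f:X\to C$ with a section. The surface $X$ is smooth projective, $f$ is smooth over $U$, and $f^{-1}(S)$ is a reduced simple normal crossings divisor.
* The algebraic monodromy group of $\mathbb H=H_1(J,\mathbf Q)=R^1f_*\mathbf Q(1)|_U$ is connected. In particular, every rank one summand of $\mathbb H_{\mathbf C}$ is trivial.

**The non-unitary part.** The center $\mathcal Z$ of $\operatorname{End}(\mathbb H)$ is a product of number fields. The Hodge structure on $\operatorname{End}(\mathbb H)$ is an action of a connected group by algebra automorphisms, so it is trivial on $\mathcal Z$. Thus $\mathcal Z\subset\operatorname{End}(J)\otimes\mathbf Q$.

The isotypic components of $\mathbb H_{\mathbf C}$ are cut out by idempotents $e_\tau$, indexed by the homomorphisms $\tau:\mathcal Z\to\mathbf C$. Let $e$ be the sum of those $e_\tau$ whose component is not unitary. Let $K_0$ be a Galois number field containing every $\tau(\mathcal Z)$, so that $e\in\operatorname{End}(J)\otimes K_0$. For an elliptic surface, $e=1$ and $K_0=\mathbf Q$.

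**Lemma 3.** *Suppose that a character $\chi_0$ of order $n$ occurs in $A(U^{ab})\otimes\mathbf C$, and let $U'$ be the cyclic cover it defines. Then at least $\varphi(n)/[K_0:\mathbf Q]$ generators of $\langle\chi_0\rangle$ occur in $e\,\kappa(J(U')\otimes\mathbf C)$.*

*Proof.* Consider the pairs $(\chi,\tau)$ such that $\chi$ occurs in $e_\tau\kappa(J(U')\otimes\mathbf C)$. This set is stable under $\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q)$. It contains a pair $(\chi_0,\tau)$ with $\tau$ belonging to a rational isotypic component of infinite monodromy. Some conjugate of $\tau$ is non-unitary, since a discrete relatively compact group is finite. Conjugate the pair accordingly, and take its orbit under $\operatorname{Gal}(\overline{\mathbf Q}/K_0)$. ∎

## 3. Twisted cohomology and Manin's map

Write $\Omega=\Omega^1_C(\log S)$, and write $\Omega_X^\bullet$ for the de Rham complex with logarithmic poles along $f^{-1}(S)$. Let $\widetilde V$ be the first relative logarithmic de Rham cohomology of $f$. It has a connection $\nabla$ with nilpotent residues, a Hodge subbundle $\widetilde F$, and a Kodaira–Spencer map $\theta:\widetilde F\to(\widetilde V/\widetilde F)\otimes\Omega$.

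Put $V=e\widetilde V$ and $F=e\widetilde F$. The polarization makes $V$ self-dual, with $F$ Lagrangian. A tilde will always denote the analogous object formed from $\widetilde V$. Set
$$I=\{\delta\in\mathbf Z:-|S|<\delta\le0\}.$$

**Lemma 4.** *Let $L$ be a line bundle on $C$ with $\deg L\in I$. After tensoring with $L$, each of the complexes*
$$F\otimes\Omega[-1],\qquad [F\xrightarrow{\theta}(V/F)\otimes\Omega],\qquad V/F$$
*has cohomology only in degree $1$. If $L\not\cong\mathcal O$, the same holds for $\widetilde V$, and $H^0(L)=H^1(\Omega\otimes L)=0$.*

*Proof.* By Simpson [Sim], the logarithmic Higgs bundle $\widetilde F\oplus\widetilde V/\widetilde F$ is polystable of degree zero, and its summands correspond to those of $\mathbb H_{\mathbf C}$.

A nonzero class in degree $0$ is a map from $L^{-1}$ into the kernel of the Higgs field. Since $\deg L^{-1}\ge0$, it identifies $L^{-1}$ with a rank one summand. The corresponding local system is trivial. So $L\cong\mathcal O$, and this cannot happen for $V$, which has no unitary summand.

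Serre duality reduces degree $2$ to degree $0$ for $L^{-1}(-S)$, which has negative degree. The last assertion is immediate. ∎

Denote the three cohomology groups by $H^{2,0}(L)$, $H^{1,1}(L)$ and $H^{0,2}(L)$. Let $P^\delta=\operatorname{Pic}^\delta(C)$, with Poincaré bundle $\mathcal P$ trivialized along a fixed point $o\in C$. For $\delta\in I$, the groups $H^{a,b}(L)$ form vector bundles on $P^\delta$, compatibly with base change. Let $h$ be the largest rank of $H^{1,1}$.

**Spreading out.** Choose a smooth finitely generated $\mathbf Z$-algebra $R\subset\mathbf C$ over which all these data are defined and retain their properties. The data include the points of $S$, the fiber components, the endomorphisms of $J$, and the coefficients of $e$. By constructibility we may assume that Lemma 4 holds on every geometric fiber. We may also assume that the $H^i(X,\mathcal O_X)$ are free over $R$. We will enlarge $R$ finitely many more times, to spread out data depending only on $f$ and $e$.

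For a large prime $p$, put $k=\overline{\mathbf F}_p$ and $W=W(k)$. There is an embedding $R\subset W$: take a $k$-point of $R$ and lift étale coordinates to algebraically independent elements. Identify an algebraic closure of $W[1/p]$ with $\mathbf C$ over $R$. **All constants below depend only on the data over $R$.**

Let $L$ have degree in $I$ and a connection with logarithmic poles on $S$. It may be defined over $k$, over $W$, or in a family. Put
$$\mathcal F(L)=\mathbb H^1(F\otimes L\xrightarrow{\nabla}V\otimes\Omega\otimes L),\qquad
\mathcal D(L)=\mathbb H^1(V\otimes L\xrightarrow{\nabla}V\otimes\Omega\otimes L).$$
Lemma 4 gives exact sequences of locally free modules
$$0\to H^{2,0}(L)\to\mathcal F(L)\xrightarrow{\rm gr}H^{1,1}(L)\to0,\qquad
0\to\mathcal F(L)\to\mathcal D(L)\to H^{0,2}(L)\to0.\tag{2}$$

If $L$ is nontrivial on every fiber, then (2) also holds with tildes, and there are compatible identifications
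$$H^1(X,\Omega_X^1\otimes L)=\widetilde H^{1,1}(L),\quad
\mathbb H^2(X,\Omega_X^{\ge1}\otimes L)=\widetilde{\mathcal F}(L),\quad
\mathbb H^2(X,\Omega_X^\bullet\otimes L)=\widetilde{\mathcal D}(L).\tag{3}$$
These come from the Leray spectral sequences for logarithmic de Rham cohomology. The contributions of fiber degrees $0$ and $2$ are subquotients of $H^1(\Omega\otimes L)$ and $H^0(L)$, so they vanish.

The next lemma is a twisted form of Manin's construction [Ma].

**Lemma 5.** *There are an effective divisor $\Delta$ on $C$ and integers $r,m_0$ with the following property. For $p$ large, each logarithmic connection $L$ on $C_k$ of rank one and degree in $I$ has a linear map*
$$\mu:\mathcal F(L)\to H^0(C_k,L(\Delta))^{\oplus r}.$$
*These maps are algebraic in families, and compatible with horizontal inclusions $L\subset L'$. The map $\mu$ is injective if no residue of $L$ lies in $\{1,\dots,m_0\}\subset k$.*

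*Proof.* First work over $\mathbf C$. Fix a nonzero rational vector field $\partial$, and write $\partial$ also for covariant differentiation along it. A $\nabla$-stable subbundle of $F$ is unitary, because the flat Hermitian form is definite on it, so it is zero. Consequently the derivatives $\partial^i\lambda$ of rational sections $\lambda$ of $F^\perp$ span $V^\vee$ generically. Choose a basis among them and spread it out.

Let $v$ be a rational section of $F\otimes L$, and put $a=\nabla v$. Induction from $\langle\lambda,v\rangle=0$ gives
$$\langle\partial^i\lambda,v\rangle=-\sum_{l<i}\partial^{\,i-1-l}\langle\partial^l\lambda,a(\partial)\rangle.$$
Solve for $v$, expand by Leibniz's rule, and compose with a fixed rational projection $V\to F$. We obtain an operator
$$\nu(a)=\sum_lN_l\,\partial^l(a(\partial)),\qquad\text{with }\nu(\nabla v)=v\text{ for }v\in F\otimes L.$$
The finitely many rational maps $N_l:V\to F$ do not depend on $L$, and the identity persists modulo $p$. Locally $\partial$ is a fixed rational multiple of a logarithmic vector field, which preserves $V\otimes L$. So for regular $a$, the poles of $\nu(a)$ are bounded by a fixed divisor. Let $m_0$ bound their orders.

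Represent $c\in\mathcal F(L)$ by a Čech cocycle $(v_{\alpha\beta},a_\alpha)$ with $a_\beta-a_\alpha=\nabla v_{\alpha\beta}$. The sections $a_\alpha-\nabla\nu(a_\alpha)$ glue to a section of $V\otimes\Omega\otimes L(\Delta_0)$, for a fixed divisor $\Delta_0$. This section depends only on $c$. Compose with a fixed injection $V\otimes\Omega(\Delta_0)\subset\mathcal O(\Delta)^{\oplus r}$ to define $\mu(c)$. The compatibilities are clear from the formula.

Suppose that $\mu(c)=0$, and put $v_\alpha=\nu(a_\alpha)$. Then $\nabla v_\alpha=a_\alpha$ is regular. Suppose that $v_\alpha$ has a pole of order $m$ at $x$, where $1\le m\le m_0<p$. Applying $\nabla$ multiplies its leading coefficient by
$$\operatorname{Res}_xV+\operatorname{Res}_xL-m,$$
where the residues are zero if $x\notin S$. This operator is invertible under our hypothesis, a contradiction. So the $v_\alpha$ are regular. Since $v_{\alpha\beta}=\nu(a_\beta-a_\alpha)=v_\beta-v_\alpha$, we get $c=0$. ∎

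Enlarge $\Delta$ so that $\deg\Delta\ge2g+|S|$.

## 4. Frobenius and active characters

### 4.1. The divided Frobenius

A *digit* is a divisor $D=\sum_{x\in S}d_xx$ with $0\le d_x<p$. For a line bundle $L$ on $C_k$, give $L^p(D)$ the connection for which $p$-th powers are horizontal. Its residue at $x$ is $-d_x$. Call $D$ *admissible* for $L$ if both $L$ and $L^p(D)$ have degree in $I$.

We recall the construction of Deligne and Illusie [DI, §§2, 4.2]. Cover $X_{W_2}$ by affine opens with Frobenius lifts $\mathrm{Fr}_\alpha$ compatible with the boundary. If $u$ is a unit or a local equation of a boundary component, write
$$\mathrm{Fr}_\alpha^*u=u^p(1+p\,b_\alpha(u)).$$
Modulo $p$ there are $p$-linear maps $\zeta_\alpha$ from logarithmic $1$-forms to closed logarithmic $1$-forms, and $h_{\alpha\beta}$ from logarithmic $1$-forms to functions. They satisfy
$$\zeta_\alpha(d\log u)=d\log u+db_\alpha(u),\qquad h_{\alpha\beta}(d\log u)=b_\beta(u)-b_\alpha(u).\tag{4}$$
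Tensor them with $l\mapsto l^p$. The formula
$$(\eta_{\alpha\beta})\longmapsto\bigl(\zeta_\alpha(\eta_{\alpha\beta}),\ h_{\alpha\beta}(\eta_{\beta\gamma})\bigr)\tag{5}$$
then defines a $p$-linear map
$$\Phi:H^1(X_k,\Omega_X^1\otimes L)\to\mathbb H^2(X_k,\Omega_X^\bullet\otimes L^p).$$

Suppose that $D$ is admissible and that $L$ and $L^p(D)$ are nontrivial. Compose $\Phi$ with $L^p\subset L^p(D)$, apply (3), restrict to $H^{1,1}(L)$, and project by $e$. This gives
$$\Phi_D:H^{1,1}(L)\to\mathcal D(L^p(D)).$$

Formula (5) also applies to $\mathcal P$. So the $\Phi_D$ are the fibers of a morphism of vector bundles
$$\mathrm{Fr}^*H^{1,1}\to\mathcal D(\mathcal P^p(D))$$
on the complement of a finite subset of $P^\delta_k$, where $\mathrm{Fr}$ is the absolute Frobenius. As $g\ge2$, this morphism extends uniquely to $P_k^\delta$, and so defines $\Phi_D$ for every $L$. By construction and continuity:

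$$\text{If }D\le D'\text{ are admissible, then }\Phi_{D'}\text{ is }\Phi_D\text{ followed by }\mathcal D(L^p(D))\to\mathcal D(L^p(D')).\tag{6}$$

Given $L_0=L$ and successively admissible digits $D_1,D_2,\dots$, put $L_i=L_{i-1}^p(D_i)$. For $w\in H^{1,1}(L)$ define
$$c_1(w)=\Phi_{D_1}(w),\qquad c_{i+1}(w)=\Phi_{D_{i+1}}(\operatorname{gr}c_i(w)),$$
continuing as long as $c_i(w)$ lies in $\mathcal F(L_i)\subset\mathcal D(L_i)$.

Let $Z_j=Z_j(L;D_1,\dots,D_j)$ be the space of $w$ such that $c_i(w)\in\mathcal F(L_i)$ for all $i\le j$. These are $k$-subspaces
$$H^{1,1}(L)=Z_0\supset Z_1\supset Z_2\supset\cdots.$$

### 4.2. Characters

Let $U'\to U$ be a connected cyclic cover of degree $n$ prime to $p$, and let $G$ be the character group of its Galois group. By specialization of the prime-to-$p$ fundamental group [SGA1, XIII], it extends to a tame cover $Y\to C_W$ of smooth proper curves over $W$.

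Write the direct image of $\mathcal O_Y$ as $\bigoplus_{\chi\in G}L_\chi$. Each $L_\chi$ has a logarithmic connection. Its residues form a vector $s(\chi)\in([0,1)\cap\frac1n\mathbf Z)^S$, and
$$\deg L_\chi=-\sum_xs_x(\chi)\in I.$$
Multiplication of eigenfunctions shows that $\chi\mapsto(L_\chi,s(\chi))$ is a homomorphism
$$G\longrightarrow(\operatorname{Pic}(C_k)\times\mathbf R^S)\big/\{(\mathcal O(D),-D):D\in\mathbf Z^S\}.\tag{7}$$

If $\chi\ne1$, then $L_\chi$ is nontrivial on $C_k$. Either its degree is negative, or it is the reduction of a nontrivial torsion bundle of order prime to $p$. In particular, (7) is injective.

On $C_k$ we have $L_{\chi^p}=L_\chi^p(\lfloor ps(\chi)\rfloor)$ as connections. Let $D_i(\chi)$ be the $i$-th digit in the base $p$ expansion of $s(\chi)$. Starting from $L_\chi$, these digits are admissible and give $L_i=L_{\chi^{p^i}}$. Write $Z_j(\chi)$ for the resulting spaces.

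**Definition.** A character $\chi\in G$ is *active* if some $w\in\bigcap_jZ_j(\chi)$ has $c_j(w)\ne0$ for all $j\ge1$.

**Proposition 6.** *Suppose that $p$ is large and splits completely in $K_0$. Then every $\chi\ne1$ occurring in $e\,\kappa(J(U')\otimes\mathbf C)$ is active.*

*Proof.* The singularities of $X_W\times_{C_W}Y$ have the form $xy=u^m$ with $m\mid n$. Their standard resolution $\mathcal X$ is smooth and projective over $W$, with a relative simple normal crossings boundary. The map $\mathcal X\to X_W$ is log étale, and the singularities resolved are rational. Hence, over $W$ and over $k$, the logarithmic Hodge and filtered de Rham cohomology of $\mathcal X$ is the sum over $\psi\in G$ of the cohomology of $X$ twisted by $L_\psi$.

The local Frobenius lifts extend uniquely along this log étale map. So the map $\Phi$ for $\mathcal X$ is the sum of the twisted maps $\Phi$, each followed by $L_\psi^p\subset L_{\psi^p}$. Since $\mathcal X_k$ and its boundary lift and $p>2$, its logarithmic Hodge–de Rham spectral sequence degenerates [DI, 4.2.4].

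Let $\Pi\subset\operatorname{Pic}(\mathcal X)$ consist of the bundles of degree zero on the fibers over $Y$. It surjects onto the points of $J$ over the function field of $Y$. Thus $\Lambda=\kappa(\Pi)$ is a finitely generated free group, stable under $\operatorname{End}(J)$ and the covering group.

The class $\kappa(\mathcal N)$ is, up to sign, the Leray component of the Chern class of $\mathcal N$. By smooth proper base change, the Galois group of $W[1/p]$ acts trivially on $H^2(\mathcal X_{\mathbf C},\mathbf Q_\ell(1))$ for $\ell\neq p$. Taking norms of line bundles therefore gives
$$\Lambda\otimes\mathbf Q=\kappa(J(U')\otimes\mathbf Q).$$

For $\mathcal N\in\Pi$ with transition functions $u_{\alpha\beta}$, put
$$c(\mathcal N)=(d\log u_{\alpha\beta})\in\mathbb H^2(\mathcal X,\Omega_{\mathcal X}^{\ge1}).$$
Denote its reduction by $\bar c(\mathcal N)$, and its components by $c_\psi(\mathcal N)$. We prove three facts. The arguments for the last two go back to Ogus [Og] and Raynaud [Ra].

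*(i) In de Rham cohomology, $\Phi(\operatorname{gr}\bar c(\mathcal N))=\bar c(\mathcal N)$.*

The cocycle identity for $u_{\alpha\beta}$ holds modulo $p^2$, and $b_\alpha$ turns products into sums. So the cochain $b_\alpha(u_{\alpha\beta})$ has Čech coboundary $b_\beta(u_{\beta\gamma})-b_\alpha(u_{\beta\gamma})$. By (4) and (5), its total coboundary is the difference of the two sides.

*(ii) The map $\bar c(\Pi)\otimes_{\mathbf F_p}k\to\mathbb H^2(\mathcal X_k,\Omega^{\ge1})$ is injective.*

Take a shortest relation $\sum a_i\bar c_i=0$ among $\mathbf F_p$-independent classes, with $a_1=1$. By (i) and degeneration, $\sum a_i^p\bar c_i=0$. Subtracting shows that all $a_i$ lie in $\mathbf F_p$, a contradiction.

*(iii) If $\bar c(\mathcal N)=0$, then $\kappa(\mathcal N)\in p\Lambda$.*

On $\mathcal X_k$, write $d\log u_{\alpha\beta}=\omega_\beta-\omega_\alpha$ with closed logarithmic forms $\omega_\alpha$. Let $\mathcal C$ be the Cartier operator. The forms $(\mathcal C-1)\omega_\alpha$ glue. All global logarithmic $1$-forms are closed, by degeneration. The map $\mathcal C-1$ is surjective on this finite-dimensional space, since $\mathcal C$ is $p^{-1}$-linear and $k$ is algebraically closed. So we may arrange that $\mathcal C\omega_\alpha=\omega_\alpha$.

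Write $u_{\alpha\beta}=t_\beta/t_\alpha$ with rational functions $t_\alpha$. The forms $\omega_\alpha-d\log t_\alpha$ glue to a closed rational form fixed by $\mathcal C$. By Cartier's theorem it equals $d\log t$ for some $t$. Then $d\log(tt_\alpha)=\omega_\alpha$, so the divisor of $tt_\alpha$ is divisible by $p$ away from the boundary. Hence
$$\mathcal N_k\cong\mathcal N_1^p\otimes\mathcal O(B),$$
with $B$ supported on the boundary. The divisor $B$ lifts to $\mathcal X$.

On the formal completion of $\mathcal X$, the map $a\mapsto\exp(pa)$ identifies $\mathcal O$ with the units congruent to $1$ modulo $p$. By Grothendieck's existence theorem, the cokernel of $\operatorname{Pic}(\mathcal X)\to\operatorname{Pic}(\mathcal X_k)$ therefore embeds in
$$H^2(\mathcal X,\mathcal O)=H^2(X_W,\mathcal O)\oplus\bigoplus_{\psi\ne1}\widetilde H^{0,2}(L_\psi).$$
This module is free, by Lemma 4 and the choice of $R$. So $\mathcal N_1$ lifts to an element of $\Pi$. Specialization preserves $\ell$-adic Chern classes, and $\kappa$ kills boundary divisors. Thus $\kappa(\mathcal N)=p\kappa(\mathcal N_1)$, proving (iii).

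Since $p$ splits in $K_0$, we have $e\in\operatorname{End}(J)\otimes\mathbf Z_p$. Let $\Pi_e\subset\Pi$ be the preimage of $e(\Lambda/p\Lambda)$. As $p\nmid n$, the character $\chi$ occurs in $e(\Lambda/p\Lambda)\otimes k$. By (iii) and (ii), it occurs in the $k$-span of $\bar c(\Pi_e)$. Choose $\mathcal N\in\Pi_e$ with $\bar c_\chi(\mathcal N)\ne0$.

For $\psi\ne1$, the $W$-module $\widetilde{\mathcal F}(L_\psi)$ is free and embeds in $H^1(U',\mathbb H_{\mathbf C})$. So $c_\psi$ factors through $\Lambda$ and commutes with $\operatorname{End}(J)$. It follows that $\bar c_\psi(\mathcal N)$ lies in the $e$-part $\mathcal F(L_\psi)$. Now (i) gives
$$\Phi_{D_1(\psi)}(\operatorname{gr}\bar c_\psi(\mathcal N))=\bar c_{\psi^p}(\mathcal N).$$
The sequence $\chi^{p^i}$ is periodic. If some $\bar c_{\chi^{p^i}}(\mathcal N)$ vanished, then so would $\bar c_\chi(\mathcal N)$. Thus $w=\operatorname{gr}\bar c_\chi(\mathcal N)$ shows that $\chi$ is active. ∎

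## 5. Varying the line bundle

**Proposition 7.** *Let $p$ be large and $0\le j\le h$. Fix $\delta\in I$ and digits $D_1,\dots,D_{j+1}$ successively admissible in degree $\delta$. Let $\mathcal B$ be the set of $L\in P^\delta(k)$ such that $Z_j=Z_{j+1}$ and $\mu\circ c_{j+1}$ is nonzero on this space. Then*
$$|\mathcal B|=O(p^{2g(j+1)}).$$

*Proof.* Fix a very ample bundle $\mathcal O(1)$ on $P^0$ over $R$, and translate it to the other components using $o$. Put $P=P_k^\delta$. The map $u_i:L\mapsto L_i$ is a translate of multiplication by $p^i$. So, numerically,
$$u_i^*\mathcal O(1)\equiv\mathcal O(p^{2i}),\qquad\text{whereas}\qquad\mathrm{Fr}^*\mathcal O(1)=\mathcal O(p).\tag{8}$$

*Step 1: $Z_j$ is a kernel.* For $i\ge1$, let $\mathcal F_i\subset\mathcal D_i$ be the bundles on $P$ with fibers $\mathcal F(L_i)\subset\mathcal D(L_i)$. Put $\mathcal F_0=H^{1,1}$, and let $\operatorname{gr}$ be the identity on it. The expressions $\Phi_{D_i}(\operatorname{gr}c_{i-1})-c_i$ define a linear map of bundles
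$$\alpha_j:\ \mathcal E_j=\bigoplus_{i=0}^j(\mathrm{Fr}^{j-i})^*\mathcal F_i\longrightarrow\mathcal E_j'=\bigoplus_{i=1}^j(\mathrm{Fr}^{j-i})^*\mathcal D_i.$$
Its kernel at $L$ is a Frobenius twist of $Z_j$. The ranks of these bundles are bounded. We define $\alpha_{j+1}$ in the same way, and the next step applies to it too.

*Step 2: $\mathcal E_j(t)$ and $(\mathcal E'_j)^\vee(t)$ are globally generated for some $t=O(p^{2j})$.* By (2), both $\mathcal E_j$ and $(\mathcal E'_j)^\vee$ are iterated extensions of bundles $v^*\mathcal G$. Here $v=u_i\circ\mathrm{Fr}^{j-i}$, and $\mathcal G$ is one of the finitely many bundles $H^{a,b}$ or their duals. By (8), $v^*\mathcal O(1)\equiv\mathcal O(p^{i+j})$.

Over $R$, choose the first $g$ terms of a resolution of each $\mathcal G$ by sums of bundles $\mathcal O(-a)$ with $0\le a\le a_0$. The syzygies are locally free, so these resolutions remain exact after pullback. Ample line bundles on an abelian variety have no higher cohomology. By dimension shifting, neither does $(v^*\mathcal G)(m)$ for $m>a_0p^{2j}$. This vanishing passes to extensions. Castelnuovo–Mumford regularity gives the claim with $t=a_0p^{2j}+g+1$.

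Composing $\alpha_j$ with a surjection onto $\mathcal E_j$ and a fiberwise injection out of $\mathcal E_j'$, we obtain a matrix
$$\mathcal O(-t)^{\oplus a}\to\mathcal O(t)^{\oplus b}\tag{9}$$
with the same rank as $\alpha_j$ at every point. In particular, its rank is bounded.

*Step 3: the target of $\mu$ is negative.* For $\delta'\in I$, let $\mathcal W$ be the bundle on $P^{\delta'}$ with fibers $H^0(L(\Delta))$, formed using $\mathcal P$. The space of lines in $\mathcal W$ is a symmetric power of $C$. The dual of its tautological line bundle corresponds to the divisor of effective divisors containing $o$. This is ample, as one sees by pulling back to the Cartesian power of $C$.

Some power of this ample bundle, tensored with the pullback of $\mathcal O(-1)$, is still ample. Spreading out gives a constant $\varepsilon>0$ with the following property. For every smooth projective curve $u:T\to P_k^{\delta'}$, and every line bundle $\mathcal M$ with a nonzero map to $u^*\mathcal W$,
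$$\deg\mathcal M\le-\varepsilon\deg u^*\mathcal O(1).\tag{10}$$

*Step 4: $\mathcal B$ is finite.* Let $\mathcal B_\rho\subset\mathcal B$ be the part where $\dim Z_j=\rho$. It is obtained from the closed set
$$Q_\rho=\{\dim\ker\alpha_{j+1}\ge\rho\}$$
by removing the closed sets $\{\dim\ker\alpha_j>\rho\}$ and $\{\dim\ker(\alpha_{j+1},\mu)\ge\rho\}$. Here $\mu$ acts on the last summand of $\mathcal E_{j+1}$. Thus $\mathcal B_\rho$ is open in $Q_\rho$.

Suppose that $\mathcal B_\rho$ is infinite. Then there is a nonconstant map $T\to P$ from a smooth projective curve, with almost all points landing in $\mathcal B_\rho$. Put $d=\deg\mathcal O_T(1)>0$.

Apply Cramer's rule to (9) over $k(T)$. It shows that the generic kernel of $\alpha_j|_T$ is spanned by maps
$$z:\mathcal O_T(-t')\to\ker(\alpha_j|_T),\qquad t'=O(p^{2j}).$$
Project $z$ to $\mathcal F_j$, apply $\operatorname{gr}$, pull back by Frobenius, and apply $\Phi_{D_{j+1}}$. The result is a map
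$$\mathcal O_T(-pt')\to\mathcal D_{j+1}|_T.$$
Since $Z_j=Z_{j+1}$ at almost all points of $T$, it lands in the subbundle $\mathcal F_{j+1}|_T$. By the definition of $\mathcal B$, its composite with $\mu$ is nonzero for some $z$. So there is a nonzero map
$$\mathcal O_T(-pt')\to u_{j+1}^*\mathcal W|_T.$$
By (8) and (10), $pt'd\ge\varepsilon p^{2j+2}d$. Since $pt'=O(p^{2j+1})$, this is impossible for large $p$.

*Step 5: counting.* The points of $\mathcal B_\rho$ are therefore isolated in $Q_\rho$. By (9), the set $Q_\rho$ is cut out by minors of degree $O(p^{2j+2})$. Bézout's inequality on the $g$-dimensional variety $P$ bounds the number of its isolated points by $O(p^{2g(j+1)})$. Sum over $\rho\le h$. ∎

## 6. Varying the local exponents

**Proposition 8.** *In the setting of §4.2, suppose that $n$ is large and $\log n\le p\le(\log n)^2$. Then $G$ contains $O(n/(\log\log n)^2)$ active characters.*

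*Proof.* Put $N=\lceil(\log\log n)^2\rceil$. Then $N>h$ and $p^N=n^{o(1)}$. Let $\|\cdot\|$ be the $\ell^1$-norm on $\mathbf R^S$.

For $x\in S$, the homomorphism $\chi\mapsto s_x(\chi)\bmod1$ has image $\frac1{n_x}\mathbf Z/\mathbf Z$ for some $n_x\mid n$. As $p\nmid n$, for each $i\geq 0$:

$$\text{The fractional part }\{p^is_x(\chi)\}\text{ is uniformly distributed on }\tfrac1{n_x}\mathbf Z\cap[0,1)\text{ as }\chi\text{ runs over }G.\tag{11}$$

*Step 1: discard bad residues.* By (11), at most $N|S|m_0n/p=O(n/N)$ characters have a coefficient $\ge p-m_0$ in one of their first $N$ digits. Let $\Sigma$ be the set of the remaining active characters. By Lemma 5, each $\chi\in\Sigma$ has a vector $w\in\bigcap_jZ_j(\chi)$ with
$$\mu(c_i(w))\ne0\qquad(1\le i\le N).\tag{12}$$
We must show that $|\Sigma|=O(n/N)$. We may assume $|\Sigma|\ge\sqrt n$.

*Step 2: find a small displacement of the exponents.* Every $\chi\in\Sigma$ has $Z_j(\chi)=Z_{j+1}(\chi)$ for some $j\le h$. There are $p^{O(1)}$ choices for the degree and the first $h+1$ digits. By (12) and Proposition 7, the bundles $L_\chi$ with $\chi\in\Sigma$ fall into $p^{O(1)}=n^{o(1)}$ isomorphism classes on $C_k$.

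So at least $n^{1/3}$ characters share one line bundle. Their vectors $s(\chi)$ are distinct, by the injectivity of (7). By the pigeonhole principle, two of them differ by a vector $\sigma_0$ with
$$0<\|\sigma_0\|=O(n^{-1/(3|S|)}).$$
The coordinates of $\sigma_0$ sum to zero, since the two bundles have equal degree. The quotient of the two characters maps to $(\mathcal O,\sigma_0)$ under (7).

*Step 3: choose a level.* For each $\chi\in G$, the chain $Z_j(\chi)$ drops at most $h$ times. So there is a $j$ with $0\le j<N$ and
$$\#\{\chi\in G:Z_{j+1}(\chi)\ne Z_j(\chi)\}\le hn/N.\tag{13}$$
For large $n$ we have $p^{j+1}\|\sigma_0\|<\frac12$. Hence some power $\psi$ of the character from Step 2 maps to $(\mathcal O,\sigma)$, where
$$\sum_x\sigma_x=0,\qquad\tfrac12\le p^{j+1}\|\sigma\|\le1.\tag{14}$$

Fix the constant $M=4\deg\Delta+1$. Call $\chi\in G$ *good* if:

1. $\{p^js(\chi)\}+Mp^j\sigma\in[0,1)^S$;
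2. $Z_{j+1}(\chi\psi^m)=Z_j(\chi\psi^m)$ for $0\le m\le M$.

Since $\sigma_x\in\frac1{n_x}\mathbf Z$, statement (11) shows that the first condition fails for at most $Mp^j\|\sigma\|n\le Mn/p$ characters. By (13), the second fails for at most $(M+1)hn/N$ characters. It therefore suffices to show that no element of $\Sigma$ is good.

*Step 4: transport the Manin section.* Suppose that $\chi\in\Sigma$ is good, and take $w$ as in (12). For $0\le m\le M$ put
$$y^{(m)}=\{p^js(\chi)\}+mp^j\sigma\in[0,1)^S,\qquad D^{(m)}=\lfloor py^{(m)}\rfloor.$$
The first condition says that $s(\chi)+m\sigma$ stays in $[0,1)^S$ and has the same first $j$ digits as $s(\chi)$. By (7), $\chi\psi^m$ has the same line bundle and the same first $j$ digits as $\chi$. Its next digit is $D^{(m)}$. With the second condition, this gives
$$w\in Z_j(\chi)=Z_j(\chi\psi^m)=Z_{j+1}(\chi\psi^m).$$

Let $L=L_{\chi^{p^j}}$. Let $w'=\operatorname{gr}c_j(w)$, or $w'=w$ if $j=0$. We have shown that
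$$\xi_m:=\Phi_{D^{(m)}}(w')\ \text{ lies in }\ \mathcal F(L^p(D^{(m)}))\qquad(0\le m\le M).$$
Note also that $\deg L=-\sum_xy_x^{(m)}$ for every $m$.

For $m<M$, let $D'$ be the coordinatewise maximum of $D^{(m)}$ and $D^{(m+1)}$. By (14),
$$\deg L^p(D')\le p\deg L+p\sum_x\max(y_x^{(m)},y_x^{(m+1)})=\tfrac12p^{j+1}\|\sigma\|<1.$$
This degree is an integer and is at least $\deg L^p(D^{(m)})$, so $D'$ is admissible.

By (6), $\xi_m$ and $\xi_{m+1}$ have the same image in $\mathcal D(L^p(D'))$. By the injectivity in (2), they have the same image in $\mathcal F(L^p(D'))$. Lemma 5 now gives
$$\mu(\xi_m)=\mu(\xi_{m+1})$$
as $r$-tuples of rational sections of $L^p$.

Consequently $\mu(\xi_0)=\mu(\xi_M)$. This tuple consists of sections of $L^p(D''+\Delta)$, where $D''=\min(D^{(0)},D^{(M)})$. But
$$\deg L^p(D''+\Delta)\le\deg\Delta-\tfrac12Mp^{j+1}\|\sigma\|\le\deg\Delta-M/4<0.$$
So $\mu(\xi_0)=0$. Since $\xi_0=c_{j+1}(w)$, this contradicts (12). ∎

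## 7. Conclusion

*Proof of Theorem 1.* Suppose that a character of large order $n$ occurs in $A(U^{ab})\otimes\mathbf C$. By Chebotarev's theorem, the interval $[\log n,(\log n)^2]$ contains $\gg(\log n)^2/\log\log n$ primes that split completely in $K_0$. At most $\log_2n$ primes divide $n$, so we can choose such a prime $p\nmid n$.

By Lemma 3 and Proposition 6, the number of active characters is at least
$$\varphi(n)/[K_0:\mathbf Q]\gg n/\log\log n.$$
By Proposition 8 it is $O(n/(\log\log n)^2)$. Hence $n$ is bounded. This proves (1), and with it the theorem. ∎

*Proof of Corollary 2.* For (a) and (b), extend the ground field to its algebraic closure. Remove the bad fibers and the permitted branch points from the base, and apply Theorem 1.

For (c), choose one abelian cover over which all the sections are defined. Represent multiples of generators by divisors on the pulled-back surface. By the Shioda–Tate formula, their images in $X$, together with one multisection, form the required divisor.

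For (d), Jordan's theorem says that every finite subgroup of $GL_d(\mathbf C)$ has an abelian normal subgroup of index bounded in terms of $d$. The group $\pi_1(U)$ has finitely many open subgroups of each index. So there is one finite Galois cover $U_1$ on which all the representations in question have abelian image. They all occur in $A(U_1^{ab})\otimes\mathbf C$, which is finite-dimensional by Theorem 1. ∎
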